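# The Heilmann–Lieb liquid crystal conjecture in two dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1979 Heilmann and Lieb introduced two monomer-dimer models on $\mathbb Z^2$ with attractive interactions. They proved orientational order at low temperature and conjectured that translational order is absent. We prove the conjecture for both models in the whole conjectured range of chemical potentials. The open case was the one in which misaligned dimers are at least as frequent as monomers. There the transfer matrix is a perturbed critical XX chain in a field that can be far weaker than the perturbation. We control this chain by approximating it, to any order, by circuits of Lorentzian polynomials.

## 1. Introduction

A monomer-dimer system with only the hard-core interaction has no phase transition [13]. Which phases appear when an attraction is added? On the complete graph, Alberici, Contucci, Fedele and Mingione describe the phases and their fluctuations [1]. On the lattice, the central problem is the following conjecture of Heilmann and Lieb [14].

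A configuration is a matching of $\mathbb Z^2$. An edge is a *collinear link* if its endpoints are covered by two different dimers parallel to it. It is a *lateral link* if its endpoints are covered by dimers perpendicular to it. The energy is
$$-\mu\,\#\{\text{dimers}\}-a\,\#\{\text{collinear links}\}-b\,\#\{\text{lateral links}\},$$
and $\beta$ is the inverse temperature. Model I of [14] has $b=0$, and Model II has $a=0$. For $\mu+a+2b>0$ and large $\beta$, Heilmann and Lieb proved that the dimers align in both models. They conjectured that the dimers do not crystallise.

**Previous results.**

- Alberici [2] excluded translational order in a variant of Model I with unequal horizontal and vertical activities.
- Jauslin and Lieb [15] proved nematic order in Model I for $\beta a\gg e^{\beta\mu}\gg1$.
- He proved it in Model I for $-a<\mu<3a$ [11], and in Model II for $-2b<\mu<2b$ [12]. Both papers state the remaining range as an open problem.

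**Theorem 1.** *Let $a,b\ge0$, $a+b>0$ and $\mu+a+2b>0$. There are $\beta_0,c,C>0$ such that for $\beta\ge\beta_0$ there are two Gibbs measures $\nu_{\rm v},\nu_{\rm h}$, exchanged by reflection in the diagonal, with the following properties.*

1. *Both are extremal and invariant under all translations of $\mathbb Z^2$.*
2. *Under $\nu_{\rm v}$, a given site is covered by a vertical dimer with probability at least $1-e^{-c\beta}$.*
3. *If the supports of local functions $F,G$ are separated by $d$ rows or by $d$ columns, then in either measure $|\operatorname{Cov}(F,G)|\le\|F\|_\infty\|G\|_\infty\exp(-e^{-C\beta}d)$.*
4. *Every periodic Gibbs measure is a convex combination of $\nu_{\rm v}$ and $\nu_{\rm h}$.*

For the original models, the new ranges are $\mu\ge3a$ in Model I and $\mu\ge2b$ in Model II. As in [11, 12], $\beta_0$ depends on $\mu,a,b$. In their own range those papers give sharper decay rates. We do not treat the three-dimensional models of [14].

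**Method.** In a vertical background, a horizontal dimer shifts the parity of two neighbouring columns. The earlier proofs need such dimers to be much rarer than monomers. In the new range they are not rarer, and they generate the hopping term of a gapless XX chain. Monomers act on this chain as a weak in-plane field. Clusters of horizontal dimers add many-body terms that can exceed the field by an arbitrarily large power of $e^{\beta}$.

Lee–Yang methods give a gap for the unperturbed chain [20], but that gap is too small to absorb these terms perturbatively. We use instead the fact that they conserve the number of particles.

Section 2 reduces Theorem 1 to an estimate on four finite tori. Section 3 derives the spin chain and states a gap theorem for it, Theorem 6. Sections 4–6 prove that theorem, and Section 7 concludes.

Several ideas are borrowed. The doubling argument of Section 2 adapts the purity bootstrap from the proof of the Haldane gap [18]. The chessboard estimate for periodic Gibbs measures follows [9, 11]. Section 3 is in the spirit of [7]. Section 4 uses the discrete Bochner method [5], recently applied to matroid intersection in [21]. Section 5 starts from the fact that absolute values of minors define a Lorentzian polynomial [3, 6].

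**Conventions.** Put
$$p=e^{-\beta a/2},\qquad q=e^{-\beta b/2},\qquad \delta=pq,\qquad y=e^{-\beta(\mu+a+2b)/2}=\delta^\alpha .$$
The exponent $\alpha>0$ is fixed, and $\delta$ is small. Constants never depend on $\delta$ or on the volume, and $o(1)$ refers to $\delta\to0$. Sides of tori are powers of two.

## 2. A finite-size criterion

### Transfer matrix and orientational order

A site has type v, h or 0 according as it is covered by a vertical dimer, covered by a horizontal dimer, or a monomer. Up to a factor depending only on the volume, the weight of a configuration on the $L\times M$ torus is the following product. Each monomer contributes $y$. Each edge whose endpoints have different types contributes $p$ for each endpoint covered by a dimer parallel to it, and $q$ for each endpoint covered by a dimer perpendicular to it. The total weight satisfies $Z(L,M)\ge1$.

In $\mathbb R^4$, with basis $e_0,\dots,e_3$, let
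$$u_0=pe_1+\sqrt{1-p^2}\,e_2,\qquad u_{\rm h}=qu_0+\sqrt{1-q^2}\,e_3 .$$
Here $e_0$ represents an occupied vertical edge. To sites of type v, 0 and h attach, respectively, the operators
$$|e_0\rangle\langle e_1|+|e_1\rangle\langle e_0|,\qquad |u_0\rangle\langle u_0|,\qquad |u_{\rm h}\rangle\langle u_{\rm h}| .$$
A *row pattern* specifies the types and the horizontal dimers in a row. Let $T$ be the sum over row patterns of the tensor product of the site operators, multiplied by the factors of the monomers and horizontal edges of the row. Then $T$ is symmetric, its entries are nonnegative, and $Z(L,M)=\operatorname{Tr}T^M$. In particular $Z(L,2M)\le Z(L,M)^2$. The same holds for columns.

This representation also gives reflection positivity in lines bisecting edges, and hence the chessboard estimate [8, 14]. Tile the torus by $n$ congruent blocks, and let $A_1,\dots,A_n$ be the reflected copies of a block event. The estimate says that any $k$ given copies occur with probability at most $\mathbb P(\bigcap_jA_j)^{k/n}$.

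Call a site *bad* if it lies in a $2\times2$ square that is neither entirely of type v nor entirely of type h. Let $\mathcal G_s$ be the event that no $*$-connected set of at least $s$ sites has a quarter or more of its sites bad. Here $*$-connectivity allows diagonal steps.

**Lemma 2.** *We have $\mathbb P(\mathcal G_s^c)\le LM\delta^{cs}$. Suppose $\mathcal G_s$ holds and $s\le\min(L,M)/4$. Then one of the types v, h (the* sea*) occupies more than two thirds of every row and column. Moreover, every horizontal run of sites not of this type is shorter than $s$.*

*Proof.* A square that makes its sites bad contains a factor $y$ or $\delta$. By the chessboard estimate, $k$ given sites are all bad with probability at most $4^k(5^4\max(y,\delta))^{k/16}$. Counting connected sets and their subsets gives the first claim.

On $\mathcal G_s$, each $*$-component of bad sites has fewer than $s$ sites, so it is contractible. Fill in the holes of these components. The maximal filled components are pairwise non-adjacent, and their complement is connected by boundary connectivity [19]. The complement therefore has a single type, and the claim about runs follows.

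Suppose that maximal filled components cover a third of a row or column. Each component involved meets that line, and has at least as many sites as its filling has on the line. The union of the line with these components then violates $\mathcal G_s$. ∎

Let $Z_{\rm v}$ be the weight of the configurations in which more than half the sites have type v. Define $Z_{\rm h}$ likewise, so that $Z_{\rm h}(L,M)=Z_{\rm v}(M,L)$. Let $T_{\rm v}$ be the part of $T$ that comes from row patterns with a majority of type v. For aspect ratios at most 4, Lemma 2 gives
$$|Z-Z_{\rm v}-Z_{\rm h}|+|Z_{\rm v}-\operatorname{Tr}T_{\rm v}^M|\le e^{-\min(L,M)}Z. \tag{1}$$
The analogous bound holds for the column transfer matrix.

### The criterion

Say that $\mathcal P(\ell,\varepsilon)$ holds if, for some real $f$,
$$|\log Z_{\rm v}(L,M)-fLM|\le\varepsilon\qquad\text{for all }L,M\in\{\ell,2\ell\}.$$

**Proposition 3.** *There is an absolute $\varepsilon_0>0$ with the following property. If $\delta$ is small and $\mathcal P(\ell_0,\varepsilon_0)$ holds for some $\delta^{-1}\le\ell_0\le\delta^{-C}$, then the conclusions of Theorem 1 hold.*

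*Proof.* **Doubling.** Suppose numbers $x_1\ge x_2\ge\dots\ge0$ satisfy $\sum x_j=1+O(\varepsilon)$ and $\sum x_j^2=1+O(\varepsilon)$. Since $x_1\ge\sum x_j^2/\sum x_j$, it follows that
$$\sum_{j\ge2}x_j=O(\varepsilon),\qquad \sum x_j^4=\Big(\sum x_j^2\Big)^2(1+O(\varepsilon^2)). \tag{2}$$

Assume $\mathcal P(\ell,\varepsilon)$ with $e^{-\ell/2}\le\varepsilon\le\varepsilon_0$. By (1) and submultiplicativity, $Z\le Ce^{fLM}$ for $L,M\in\{\ell,2\ell,4\ell\}$. On these tori the errors in (1) are therefore $O(\varepsilon^2)e^{fLM}$.

For $L\in\{\ell,2\ell\}$, let $\theta_j$ be the eigenvalues of $T_{\rm v}$, and apply (2) to $x_j=\theta_j^\ell e^{-fL\ell}$. This gives
$$\log Z_{\rm v}(L,4\ell)=2\log Z_{\rm v}(L,2\ell)+O(\varepsilon^2).$$
We can now apply (2) to the column transfer matrix for $M\in\{2\ell,4\ell\}$, and obtain
$$\log Z_{\rm v}(4\ell,M)=2\log Z_{\rm v}(2\ell,M)+O(\varepsilon^2).$$
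Thus $\mathcal P(2\ell,C\varepsilon^2)$ holds.

By iteration, $\mathcal P(\ell,e^{-c\ell/\ell_0})$ holds for all dyadic $\ell\ge\ell_0$. The values of $f$ at scales $\ell$ and $2\ell$ differ by $O(\ell^{-2}e^{-c\ell/\ell_0})$. With $f$ now denoting their limit,
$$Z(\ell,\ell)\,e^{-f\ell^2}\to2\qquad(\ell\to\infty). \tag{3}$$

**The two phases.** Let $\nu_{\rm v}$ be a subsequential limit of the measures on the $2\ell\times2\ell$ torus conditioned on a majority of type v. Let $\nu_{\rm h}$ be its reflection. The measure $\nu_{\rm v}$ is translation invariant. It is Gibbs because, by Lemma 2, a local change affects the conditioning with vanishing probability. A site not of the sea type lies in a filled bad component, which has probability at most $\delta^c$. This proves (2) of the theorem.

By (1), we may compute $\nu_{\rm v}$ with $T_{\rm v}$. By (2), for large $\ell$,
$$\sum_{j\ge2}|\theta_j/\theta_1|^\ell\le e^{-c\ell/\ell_0}.$$
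Inserting a function $F$ supported in $k$ rows gives a matrix bounded entrywise by $\|F\|_\infty T_{\rm v}^k$, hence of norm at most $\|F\|_\infty\theta_1^k$. The spectral decomposition now gives (3) of the theorem for rows, with rate $c/\ell_0$. Columns are treated in the same way. In particular both measures are mixing.

**No other phases.** Put $\nu=(\nu_{\rm v}+\nu_{\rm h})/2$. Let $\rho$ be a periodic Gibbs measure and $A$ a local event. We claim that $\rho(A)\le C_\rho\,\nu(A)^{1/4}$.

Regard $A$ as an event in an $\ell\times\ell$ block. Let $Z_A$ be the weight of the event that all its reflected copies occur. In each direction $Z_A$ is the trace of a power of a positive semidefinite matrix, so doubling a side at most squares it. By (3) and the chessboard estimate, for large $\ell$ and a much larger $R\times R$ torus,
$$\mathbb E\prod_j(1+\mathbf 1_{A_j})\le(1+z)^{(R/\ell)^2},\qquad z=\big(3\,\mathbb P_{2\ell\times2\ell}(A)\big)^{1/4}.$$

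Away from the boundary of an $R\times R$ box, $\rho$ is at most $e^{C(\beta)R}$ times the torus measure, because a boundary layer can be replaced by monomers. Jensen's inequality gives
$$\log2\,\sum_j\rho(A_j)\le(R/\ell)^2z+O_\beta(R).$$
A fraction of the $A_j$, bounded below independently of $\ell$, are translates of $A$ by periods of $\rho$. Let $R\to\infty$, and then $\ell\to\infty$ along the subsequence. The claim follows.

Hence $\rho\ll\nu$. The measures $\nu_{\rm v},\nu_{\rm h}$ are distinct and ergodic under every finite-index sublattice, which proves (4).

The same argument applies to two non-interacting copies of the model. Let $\nu_{\rm v}=\int\nu_\omega\,d\omega$ be the extremal decomposition. Then $\int\nu_\omega\otimes\nu_\omega\,d\omega$ is a translation-invariant Gibbs measure of the doubled model, so it is a mixture of the four products of $\nu_{\rm v},\nu_{\rm h}$. Its marginals force it to equal $\nu_{\rm v}\otimes\nu_{\rm v}$. Therefore $\nu_\omega=\nu_{\rm v}$ almost surely, which proves extremality. ∎

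## 3. Reduction to a spin chain

### Multiplicative power series

We use operator-valued power series on a ring of $L$ sites. Each variable has a *support*, which is an arc of bounded length, and each site lies in boundedly many supports. Bond $i$ joins sites $i$ and $i+1$, and its variable $\zeta_i$ has these two sites as support. A monomial splits into *connected* monomials according to the overlaps of the supports of its variables.

A *family with base $w$* is a series specified by one operator $W_m$ on the support of each connected monomial $m$. The coefficient of a general monomial is the tensor product of the $W_m$ over its components, with the single-site operator $w$ on all other sites. The family is *bounded* if $\|W_m\|\le C^{\deg m}$.

Products of bounded families are bounded families. Families with base $1$ are exactly the exponentials of sums of terms $mY_m$, where $m$ is connected and $Y_m$ acts on its support. If the degrees and norms of these terms are bounded, Cauchy's estimate shows that the exponential is bounded.

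Given an order $N$, we write $\equiv$ for equality of all terms of degree at most $N$. The Schatten $k$-norm is denoted by $\|\cdot\|_k$.

**Lemma 4.** *Let $W\equiv W'$ be bounded families whose base has norm 1. Evaluate them at variables of modulus at most $\rho$, where $\rho$ is small and $L\rho^{N+1}\le1$. Then, for $1\le k\le\infty$,*
$$\|W'-W\|_k\le CL\rho^{N+1}\|W\|_k .$$

*Proof.* For a set $Y$ of sites, let $W_Y$ be the operator on $Y$ obtained by summing the monomials supported in $Y$. Put $n(Y)=\|W_Y\|_k/\|w\|_k^{|Y|}$.

Split $W_Y$ according to the component, if any, that covers a site $i$. Schatten norms are multiplicative under tensor products, and at most $C^j$ connected monomials of degree $j$ cover $i$. Induction on $|Y|$ therefore gives
$$n(Y)\ge n(Y\setminus i)\Big(1-\sum_{j\ge1}(C\rho)^j\Big)\ge\tfrac12\,n(Y\setminus i).$$

Now expand $W'-W$ over nonempty collections of disjoint components carrying $W'_m-W_m$, with $W_Y$ on the remaining sites. Each such component has degree greater than $N$. The relative norm of the sum is at most $(1+C\rho^{N+1})^L-1$. ∎

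### The effective Hamiltonian

On $(\mathbb R^2)^{\otimes L}$, let $\sigma_i^\pm$ create and remove a particle at site $i$, and put
$$n_i=\sigma_i^+\sigma_i^-,\qquad K_i=\sigma_i^+\sigma_{i+1}^-+\sigma_i^-\sigma_{i+1}^+,\qquad X=\sum_i(\sigma_i^++\sigma_i^-).$$
An operator has *charge $j$* if it changes the particle number by $j$. It is *neutral* if $j=0$. We consider real symmetric operators
$$H=\sum_iK_i+\eta X+V, \tag{4}$$
where $V$ is a 2-periodic sum of local terms, one for each arc of $n_0$ sites.

**Proposition 5.** *Fix $B$ and put $\eta=\delta^{\alpha-4}$. There are $n_0=n_0(\alpha,B)$ and an operator (4), with local terms independent of $L$, such that*
$$Z_{\rm v}(L,M)=(1+o(1))\operatorname{Tr}e^{M\delta^6H/2}+o(1)\,Z(L,M)$$
*whenever $L,M\in\{\ell,2\ell\}$, $\ell\ge\delta^{-1}$ and $\ell^2\delta^B=o(1)$. If $\alpha\ge4$, the charge-$j$ part of each term of $V$ has norm $O(\delta^2\eta^{|j|})$. If $\alpha<4$, each term has norm $o(\eta)$.*

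*Proof.* **Truncation.** Fix a large power of two $s$ such that $\mathbb P(\mathcal G_s^c)\le LM\delta^B$. Let $T_*$ be the part of $T$ in which all runs of non-v sites are shorter than $s$.

On $\mathcal G_s$ with sea v, all rows satisfy this restriction. On $\mathcal G_s$ with sea h, the restriction forces a bad site in each of $LM/s$ disjoint row segments. That event has probability at most $(s\delta^c)^{LM/s}$. Hence $Z_{\rm v}=\operatorname{Tr}T_*^M+o(1)Z$.

Put $\rho=\max(y,\delta)^{1/s}$. Multiply each run by $\zeta_i/\rho$ for every bond $i$ that touches it. The row weight of a run is at most $\max(y,\delta)$, so $T_*$ becomes a bounded family. Its value at $\zeta_i=\rho$ is the original operator. Fix $N\ge3$ with $\rho^N\le\delta^B$.

**Projection.** The operator $P_0=T_*(0)^2$ projects onto $\operatorname{span}(e_0,e_1)^{\otimes L}$. For $\zeta$ near 0, let $P(\zeta)$ be the spectral projection of $T_*^2$ for the eigenvalues near 1. Define $U(\zeta):\operatorname{Ran}P_0\to\operatorname{Ran}P(\zeta)$ by parallel transport along rays from 0, that is, by $PU=U$ and $P\,dU=0$. Then $U^{\mathsf T}U=1$ and $UU^{\mathsf T}=P$.

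These conditions are stable under tensor products. Hence the Taylor series of $U$ and of $R=U^{\mathsf T}T_*^2U$ are families. Let $\tilde U$ be the bounded family obtained from $U$ by deleting the connected coefficients of degree greater than $N$. Let $\delta^6H$ be the truncation of $\log R$ at degree $N$.

Since $(1-P)T_*^2$ vanishes at 0, for $k=N+1$ we have
$$T_*^{2k}\equiv\tilde Ue^{k\delta^6H}\tilde U^{\mathsf T},\qquad \tilde U^{\mathsf T}\tilde U\equiv1 .$$
Apply Lemma 4 at $\zeta_i=\rho$, with Schatten indices $M/2k$ and $\infty$ respectively. This gives
$$\operatorname{Tr}T_*^M=(1+O(LM\delta^B))\operatorname{Tr}e^{M\delta^6H/2}.$$

**The terms of $H$.** Put $\Delta=T_*^2-P_0$. The resolvent expansion gives $\log R=P_0\Delta P_0+\cdots$. The further terms are universal combinations of products of $P_0$ with at least two Taylor terms of $\Delta$.

Call monomers and horizontal dimers *defects*. The operator $P_0$ is itself the transfer matrix of two rows without defects. Each local term of $\delta^6H$ is therefore a bounded linear combination of operators of norm at most 1, each multiplied by the weight of a finite pattern of defects in a sea of type v.

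Define a particle to be $e_0$ on even sites and $e_1$ on odd sites. A horizontal dimer meets one column of each parity. So a pattern with $k$ monomers contributes only to charges $|j|\le k$.

Patterns with one defect arise only from $P_0\Delta P_0$. They give exactly $\delta^6\sum K_i+y\delta^2X$, and $y\delta^2=\delta^6\eta$. The other patterns have the following weights.

- Without monomers, the weight is $\delta^{\text{perimeter}}\le\delta^8$.
- With one monomer and at least one horizontal dimer, there are at least six factors $p$ and six factors $q$. The weight is at most $y\delta^6=\delta^{10}\eta$.
- With $k\ge2$ monomers, the weight is at most $y^k\delta^2=\delta^{4k+2}\eta^k$.

These bounds give both claims about $V$. ∎

The core of the proof is the following result. Its essential feature is that the neutral part of $V$ may be much larger than $\eta$.

**Theorem 6.** *Fix $A\ge1$ and $B,n_0,C_0$. Let $H$ be as in (4), with $\delta^A\le\eta\le A$. Suppose the charge-$j$ part of each term of $V$ has norm at most $C_0\delta^2\eta^{|j|}$. Then there is $0<t\le\delta^{-A-4}$ such that*
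$$\operatorname{Tr}e^{2tH}=(1+o(1))\big(\operatorname{Tr}e^{tH}\big)^2,$$
*uniformly in such $H$ and in dyadic $L\in[\delta^{-1},\delta^{-B}]$.*

Consequently the top eigenvalue $E_L$ of $H$ is simple, with a gap of at least $\delta^{A+4}$. Also $\operatorname{Tr}e^{t'H}=(1+o(1))e^{t'E_L}$ for all $t'\ge\delta^{-A-4}$.

## 4. Lorentzian circuits mix

We use three facts about Lorentzian polynomials [6, §2].

- **(L1)** A homogeneous multi-affine polynomial of degree $d$, in which every square-free monomial of degree $d$ has a positive coefficient, is Lorentzian if each derivative of order $d-2$ has a Hessian with at most one positive eigenvalue. Nonnegative linear forms are Lorentzian.
- **(L2)** The class is closed under products, partial derivatives, and linear substitutions with nonnegative coefficients.
- **(L3)** A nonzero Lorentzian polynomial is log-concave on the positive orthant.

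Regard an operator on some set of sites as a *node*, with an input leg and an output leg at each site. An input leg is *present* if it is occupied, and an output leg is *present* if it is empty. The *polynomial of the node* is $\sum_SF(S)z^S$, where $F(S)$ is the matrix entry whose set of present legs is $S$. It is homogeneous if the operator is neutral.

In a product of nodes, a *wire* joins an output leg to an input leg, and exactly one of the two is present. Summing over the state of a wire amounts to identifying its two variables and differentiating at 0. By (L2), products and tensor products of Lorentzian nodes are Lorentzian.

A *slot* is a single-site node with two states. It equals $1$ when *unused*. When *used* it equals $c\sigma^+$ (a creation slot) or $c\sigma^-$ (an annihilation slot), where $c>0$. Give it a third leg, which is present when a creation slot is used or an annihilation slot is unused. The two polynomials are
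$$z_{\rm in}+z_{\rm out}+cz_3,\qquad z_3(z_{\rm in}+z_{\rm out})+cz_{\rm in}z_{\rm out}.$$
Both are Lorentzian by (L1).

Let $0<x<1$. To make a node *leaky*, insert $(1+x\sigma^+)(1+x\sigma^-)$ on each input leg and $(1+x\sigma^-)(1+x\sigma^+)$ on each output leg.

**Lemma 7.** *The entries $F(S)$ of a leaky nonzero Lorentzian node are positive, and $x\le F(S+i)/F(S)\le2/x$ for input and output legs $i\notin S$. Define a matrix on the legs outside $S$ by*
$$P_{ii}=1,\qquad P_{ij}=1-\frac{F(S)F(S+i+j)}{F(S+i)F(S+j)}\quad(i\ne j).$$
*Then $\sum P_{ij}c_ic_j\ge\frac{x^2}2\sum'c_i^2$, where $\sum'$ runs over the input and output legs.*

*Proof.* Let $f$ be the original polynomial, and let $\mathbf 1$ be the indicator vector of the input and output legs. Then $F(S)=\partial^S\Phi(0)$, where
$$\Phi(z)=f(z+x\mathbf 1)\,e^{x\mathbf 1\cdot z}.$$
This function is the limit, at $w=1$ and as $k\to\infty$, of the Lorentzian polynomials $f(z+xw\mathbf 1)(w+x\mathbf 1\cdot z/k)^k$. Hence $G=\partial^S\Phi$ is log-concave. At $z=0$ this says
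$$P\succeq\operatorname{diag}\big(G\,\partial_i^2G/(\partial_iG)^2\big).$$

As a function of one input or output variable, $\Phi$ is built from $e^{xz}$ and $(z+x)e^{xz}$ with nonnegative coefficients. Their derivatives of orders $0,1,2$ at 0 are $(1,x,x^2)$ and $(x,1+x^2,2x+x^3)$. It follows that $xG\le\partial_iG\le2G/x$ and $\partial_i^2G\ge x\,\partial_iG$. ∎

A *Lorentzian circuit with leak $x$* is an operator
$$\tilde W=\sum_{\mathcal U}\Psi(\mathcal U)\,W_{\mathcal U}.$$
Here $W_{\mathcal U}$ is a fixed product of leaky slots and leaky nonzero neutral Lorentzian nodes, in which $\mathcal U$ is the set of used slots. The product begins and ends with a layer of leaky single-site identity nodes.

The function $\Psi$ must be positive and *weak*. This means that there are symmetric numbers $d_{ee'}\ge0$, with $\sum_{e'}d_{ee'}\le\frac12$ for each slot $e$, such that for distinct $e,e'\notin\mathcal U$,
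$$\left|\left(\frac{\Psi(\mathcal U)\Psi(\mathcal U+e+e')}{\Psi(\mathcal U+e)\Psi(\mathcal U+e')}\right)^{\pm1}-1\right|\le d_{ee'}. \tag{5}$$

**Proposition 8.** *Let $\tilde W$ be a Lorentzian circuit on $L$ sites. If $\varepsilon=L^2x^{-6}(1+x/2)^{-m}$ is small, then $\operatorname{Tr}\tilde W^{2m}=(1+O(\varepsilon))(\operatorname{Tr}\tilde W^m)^2$, with an absolute constant.*

*Proof.* Stack $m$ copies of the circuit, and fix the external input $I$ and output $I'$. The states $\omega$ of the internal wires and slots form a hypercube with positive weights $f(\omega)$. Let $\mathbb E$ be the expectation for the normalised weights $f/Z$.

For a wire or slot $e$, let $\omega\cup e$ be the state of the legs obtained by making its absent leg present. If $e$ is a slot whose leg is already present, nothing changes. The product formula for $f$ makes sense on these states, and $f(\omega\cup e)$ does not depend on $\omega_e$.

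For a function $u$, let $\nabla_eu$ be its increment when $e$ is flipped. Put
$$g_e=\frac{f(\omega\cup e)}{f(\omega)}\nabla_eu,\qquad \mathcal Lu=\sum_eg_e .$$
Then $\mathcal L$ is an irreducible reversible generator. Moreover $\mathbb E[Gg_e]=0$ whenever $G$ does not depend on $\omega_e$.

**Bochner identity.** A node *owns* $e$ in the state $\omega$ if it contains the absent leg of $e$. For $e\ne e'$, let $P_{ee'}$ be the entry from Lemma 7 if they have the same owner, and 0 otherwise.

The sum of $\nabla_eu\,\nabla_{e'}u$ over the four corners of an $(e,e')$-square is $(\nabla_e\nabla_{e'}u)^2$. The weight $f(\omega\cup e\cup e')$ is constant on the square. Therefore
$$\mathbb E[g_eg_{e'}]=\mathbb E[P_{ee'}g_eg_{e'}]+h_{ee'}+r_{ee'},\qquad h_{ee'}=\frac1Z\sum_{\rm squares}f(\omega\cup e\cup e')(\nabla_e\nabla_{e'}u)^2 .$$
The remainder $r_{ee'}$ comes from the ratio in (5). It occurs only for two slots in the same copy, and only at the corner where both legs are absent.

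At that corner, $|\nabla_eu\,\nabla_{e'}u|$ is at most the value of
$$(\nabla_eu)^2+(\nabla_{e'}u)^2+2(\nabla_e\nabla_{e'}u)^2$$
at the opposite corner. With $m_e=\mathbb E[g_e^2;\ e\text{ present}]$, we obtain
$$|r_{ee'}|\le d_{ee'}(2h_{ee'}+m_e+m_{e'}).$$

**Weights.** Put $\chi_e=(1+x/2)^{k-1}$ for the slots, internal wires and output wires of the $k$th copy. Multiply the identity by $\chi_e^2$, sum over $e\ne e'$, and add the diagonal terms $\chi_e^2\,\mathbb Eg_e^2$. The remainders are absorbed by the $h_{ee'}$ and by the diagonal terms of the present slots. What remains is
$$\mathbb E\Big[\mathcal Lu\sum_e\chi_e^2g_e\Big]\ge\mathbb E\sum_{\rm nodes}\ \sum_{e,e'\text{ owned by the node}}\chi_e^2P_{ee'}g_eg_{e'} .$$

The weight $\chi$ is constant on the legs of each node, except for the identity nodes at the start of a copy. At such a node, the form differs from $\sum P_{ee'}\chi_eg_e\chi_{e'}g_{e'}$ by at most one term $(\chi_e-\chi_{e'})^2P_{ee'}g_eg_{e'}$. Since $|P_{ee'}|\le1$, this term is at most $\frac{x^2}8(\chi_e^2g_e^2+\chi_{e'}^2g_{e'}^2)$ in modulus. Lemma 7 now gives
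$$\mathbb E\Big[\mathcal Lu\sum_e\chi_e^2g_e\Big]\ge\frac{x^2}4\sum_{{\rm wires}\ e}\chi_e^2\,\mathbb Eg_e^2. \tag{6}$$

**Decay.** Flipping one bit of $I$ multiplies $f$ by a function $F\in[x/2,2/x]$ of one wire $e_0$ in the first copy. Flipping one bit of $I'$ gives a similar function $G$ of one wire $e_1$ in the last copy.

Solve $\mathcal Lu=F-\mathbb EF$. The left side of (6) is then $\mathbb E[Fg_{e_0}]$, so
$$\chi_{e_1}(\mathbb Eg_{e_1}^2)^{1/2}\le4x^{-2}\|F\|_\infty .$$
Since $\operatorname{Cov}(F,G)=\mathbb E[Gg_{e_1}]$, it follows that
$$\frac{\mathbb E[FG]}{\mathbb EF\,\mathbb EG}=1+O\big(x^{-6}(1+x/2)^{-m}\big).$$
This is the cross ratio of four entries of $\tilde W^m$. Multiplying at most $L^2$ such ratios gives, for all $I,I'$,
$$\tilde W^m(I,I')\,\tilde W^m(I',I)=(1+O(\varepsilon))\,\tilde W^m(I,I)\,\tilde W^m(I',I').$$
Sum over $I$ and $I'$. ∎

## 5. Neutral evolutions are Lorentzian to any order

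In this section the variables are the bond variables $\zeta_i$. They will be evaluated at a number $\tau>0$ with $\tau=o(1)$.

Let $I,I'$ be particle configurations of equal size on an arc. The *current* $J_i$ is the number of particles of $I$ to the left of bond $i$, minus the corresponding number for $I'$. A term
$$\prod_i\zeta_i^{m_i}\,|I'\rangle\langle I|$$
is *admissible* if the monomial is connected, $I$ and $I'$ are configurations on its support, and $m_i-|J_i|\in\{0,2,4,\dots\}$ for all $i$.

Commutators of admissible terms are sums of admissible terms. A sum of admissible terms is *free* if it is a linear combination of nested commutators of the $\zeta_iK_i$.

On a finite arc, a product $W$ of exponentials of admissible polynomials has entries
$$\langle I'|W|I\rangle=\prod_i\zeta_i^{|J_i|}\;w_{I,I'},$$
where $w_{I,I'}$ is an entire function of the squares $\zeta_i^2$. Call $w_{I,I'}(0)$ the *leading coefficients*. We call $W$ *generic* if none of them vanishes, and *positive* if those with $\sum|J_i|\le N$ are positive.

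### Perturbed absolute values of minors

**Lemma 9.** *For each $k$ there is $\varepsilon>0$ with the following property. Let $p_1,\dots,p_k\in\mathbb R^2$ be pairwise independent, and put $M^0_{uv}=|\det(p_u,p_v)|$. Let $E$ be symmetric with $|E_{uv}|\le\varepsilon$. Suppose that for distinct $u,u',v,v'$,*
$$|E_{uv}+E_{u'v'}-E_{uv'}-E_{u'v}|\le\varepsilon\,\frac{M^0_{uu'}M^0_{vv'}}{M^0_{uv}M^0_{u'v'}}. \tag{7}$$
*Then the matrix $M_{uv}=M^0_{uv}e^{E_{uv}}$ has at most one positive eigenvalue.*

*Proof.* For $u,v<k$ we have $M^0_{uv}/(M^0_{uk}M^0_{vk})=|t_u-t_v|$ for some reals, which we may order as $t_1<\dots<t_{k-1}$. Write
$$D_{uv}=\frac{M_{uv}}{M_{uk}M_{vk}}=|t_u-t_v|\,e^{F_{uv}}.$$
Then $|F_{uv}|\le3\varepsilon$. By (7) with $v'=k$,
$$|F_{uv}-F_{u'v}|\le\varepsilon\,|t_u-t_{u'}|/|t_u-t_v| .$$
So $D_{uv}-|t_u-t_v|$ is $C\varepsilon$-Lipschitz in each of $t_u$ and $t_v$.

Let $\gamma_i=t_{i+1}-t_i$. On zero-sum vectors, use the basis of differences of consecutive unit vectors. In this basis the matrix of $|t_u-t_v|$ is $-2\operatorname{diag}(\gamma_i)$. The $(i,j)$ entry of the perturbation is $O(\varepsilon)\min(\gamma_i,\gamma_j)$, hence $O(\varepsilon)\sqrt{\gamma_i\gamma_j}$.

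For small $\varepsilon$, the form $D$ is therefore negative on zero-sum vectors. The matrix $M$ is congruent to $\begin{pmatrix}D&\mathbf 1\\ \mathbf 1^{\mathsf T}&0\end{pmatrix}$, which is then nonpositive on a hyperplane. ∎

**Lemma 10.** *Fix an arc and a free polynomial $Y$ on it such that $e^Y$ is generic and positive. Let $Y'$ be an admissible polynomial of degree at most $N$ with $o(1)$ coefficients. Let $W$ be $e^Ye^{Y'}$ or $e^{Y'}e^Y$. Then there is a bounded family $\hat W\equiv W$ whose value at $\zeta_i=\tau$ is a nonzero Lorentzian node for small $\delta$.*

*Proof.* Let $w^0$ and $w$ be the entire functions belonging to $e^Y$ and $W$. Define $\hat W$ by multiplying each entry of $W$ by the sign of $w^0_{I,I'}(0)$.

These signs factorise across bonds of zero current, so $\hat W$ is a bounded family. Positivity gives $\hat W\equiv W$. By genericity, $\log(w/w^0)$ is analytic and uniformly $o(1)$ on a fixed small polydisc. At $\zeta_i=\tau$, all neutral entries of $\hat W$ are positive.

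We check (L1). Let the arc have $k$ sites, and fix a set $S$ of $k-2$ legs. Let $M_{uv}$ be the entry of $\hat W$ with present legs $S+u+v$, and let $M^0_{uv}$ be the absolute value of the corresponding entry of $e^Y$. Then $M_{uv}=M^0_{uv}e^{E_{uv}}$, with $E_{uv}=\log(w/w^0)=o(1)$.

By the Jordan–Wigner transformation, $Y$ is a number-conserving quadratic form in fermions. So the entries of $e^Y$ are the minors of a $k\times k$ matrix $g$. Up to sign, these are the maximal minors of $(g\mid\mathrm{Id})$, with columns indexed by the present legs. Projecting along the columns in $S$ shows that $M^0$ has the form required in Lemma 9.

It remains to check (7). For a bond $i$, let $a_u$ indicate that leg $u$ lies to its left. The current of $S+u+v$ through the bond is $Q_i+a_u+a_v$, where $Q_i$ is an integer depending only on $S$. Its absolute value is affine in $a_u+a_v$ unless $Q_i=-1$. In that case it equals $1-a_u-a_v+2a_ua_v$.

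By genericity, the ratio on the right of (7) is therefore comparable to $\tau$ raised to the power
$$2\sum_{i:\,Q_i=-1}(a_u-a_{v'})(a_{u'}-a_v)\ \le\ 2d .$$
Here $d$ is the number of bonds with $Q_i=-1$ that separate $\{u,u'\}$ from $\{v,v'\}$.

At each of these $d$ bonds, the four entries on the left of (7) have zero current. Setting $\zeta_i=0$ splits each of them into a left factor and a right factor, so the alternating sum in (7) vanishes. This sum is analytic in the squared variables and is $o(1)$ on a fixed polydisc. By Schwarz's lemma it is $o(1)\tau^{2d}$ at $\zeta_i=\tau$. Lemma 9 applies. ∎

### Cutting the ring into blocks

**Proposition 11.** *Fix $N$, $s>0$ and a dyadic period. Let*
$$Y=s\sum_i\zeta_iK_i+Y',$$
*where $Y'$ is a periodic sum of admissible terms of degree at most $N$ with $o(1)$ coefficients. On every sufficiently large dyadic ring there is a bounded family $\hat W\equiv e^Y$ whose value at $\zeta_i=\tau$ is a nonzero Lorentzian node for small $\delta$.*

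*Proof.* By rescaling the variables we may take $s=2$. Let $n$ be a large dyadic multiple of the period. The $2n$-periodic admissible sums, modulo degrees greater than $N$, form a finite-dimensional nilpotent Lie algebra. The free ones form a subalgebra $\mathfrak g$.

Let $\mathfrak g_1\subset\mathfrak g$ consist of the elements that use no bond in $2n\mathbb Z$, and $\mathfrak g_2$ of those that use no bond in $n+2n\mathbb Z$. Exponentials of their elements are tensor products of gates on blocks of $2n$ sites. We call such an exponential generic or positive if its gates are.

We use the following *splitting*. Divide the connected monomials periodically into two classes. Then any $e^Z$ can be written as $e^Z\equiv e^{Z_1}e^{Z_2}$, where $Z_j$ contains only monomials of class $j$. This follows by solving degree by degree. If $Z$ is free, so are the $Z_j$. If the coefficients of $Z$ are $O(\varepsilon)$ with $\varepsilon\le1$, so are those of the $Z_j$, with a constant depending only on $N$.

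**A positive factorisation.** Put
$$\varphi_i=\frac{\operatorname{dist}(i,2n\mathbb Z)}n,\qquad Y_1=\sum_i\varphi_i\zeta_iK_i,\qquad Y_2=\sum_i(1-\varphi_i)\zeta_iK_i,\qquad g_0=e^{Y_1+Y_2}.$$
Consider the coefficient of a connected monomial in $\log(e^{-Y_1}g_0e^{-Y_2})$. It is a polynomial in the $\varphi_i$ of its bonds, and it vanishes when these are all equal. It is therefore $O(1/n)$.

For $n\ge2N$, each connected monomial of degree at most $N$ has $\varphi_i\ge\frac14$ on all its bonds, or $\varphi_i\le\frac34$ on all its bonds. Splitting accordingly gives
$$g_0\equiv(e^{Y_1}e^{Z_1})(e^{Z_2}e^{Y_2}),\qquad Z_j\in\mathfrak g_j,\quad Z_j=O(1/n).$$

In the variables $\zeta_i'=\varphi_i\zeta_i$, the coefficients of $Z_1$ are still $O(1/n)$. The leading coefficients of $\exp\sum\zeta'_iK_i$ count shortest sequences of hops, divided by the factorial of their length. Those of order at most $N$ are thus at least $1/N!$.

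So the first factor is positive once $n$ is large in terms of $N$. The same holds for the second factor. Fix such an $n$.

**Genericity.** Since $\mathfrak g_1+\mathfrak g_2=\mathfrak g$, the product map $\exp\mathfrak g_1\times\exp\mathfrak g_2\to\exp\mathfrak g$ is a submersion, hence open. The image $\mathcal O$ of the positive pairs is therefore an open neighbourhood of $g_0$.

Leading coefficients are polynomial functions on $\mathfrak g_j$, and none of them vanishes for pure hopping on the blocks. So the image $\mathcal O'$ of the positive generic pairs is open and dense in $\mathcal O$.

The homeomorphism $g\mapsto g^{-1}g_0^2$ fixes $g_0$. Hence some $g\in\mathcal O'$ also satisfies $g^{-1}g_0^2\in\mathcal O'$. This gives
$$g_0^2\equiv g_1g_2g_3g_4,$$
with positive generic factors lying alternately in $\exp\mathfrak g_1$ and $\exp\mathfrak g_2$. They do not depend on $\delta$.

**The perturbation.** The logarithm of $g_1^{-1}e^Y(g_2g_3g_4)^{-1}$ is admissible, with $o(1)$ coefficients up to degree $N$. Split this element as $c_1c_2$, where $c_j$ is supported in the blocks of $g_j$. Then
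$$e^Y\equiv(g_1c_1)(c_2g_2)g_3g_4 .$$
Apply Lemma 10 to every block of these four layers, and multiply the resulting nodes. ∎

## 6. Proof of Theorem 6

We approximate $e^{\tau H}$ by a Lorentzian circuit. The neutral part is handled by Proposition 11. The charged terms are placed in slots, and the error from discretising their times is cancelled by $\Psi$.

Enlarge $n_0\ge2$ to a power of two, and set
$$\tau=\delta^{1/(6n_0^2)},\qquad \xi=\eta\tau,\qquad x=\delta^2\xi .$$
Choose $N$ so that $\tau^N\le\delta^{A+B+5}$. A large integer $r$ will be chosen in terms of $N$ and $n_0$. Only after that do we let $\delta\to0$.

### Step 1. Writing $\tau H$ as a power series

Take a neutral matrix unit on an arc of $n_0$ sites, and multiply it by $\prod_i(\zeta_i/\tau)^{|J_i|+2}$, the product being over the bonds of the arc. This does not change its value at $\zeta_i=\tau$. The result is an admissible term with coefficient at most $\tau^{-3n_0^2}=\delta^{-1/2}$.

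In this way the neutral part of $\tau H$ becomes the value of
$$D=\sum_i\zeta_iK_i+(\text{admissible terms with }o(1)\text{ coefficients}).$$

A *letter* $\lambda$ consists of an arc of $n_0$ sites, a site $i$ in it, a sign $\pm$, and an operator $Q$. The operator $Q$ is plus or minus a neutral matrix unit on the other sites of the arc. Put
$$G_\lambda=1+\delta n_iQ\quad\text{for the sign }+,\qquad G_\lambda=1+\delta(1-n_i)Q\quad\text{for the sign }-,$$
and
$$O_\lambda=G_\lambda\sigma_i^\pm G_\lambda^{-1}=\sigma_i^\pm(1+\delta Q).$$
We attach bond variables to $Q$ as above, so that $G_\lambda-1$ is admissible with an $o(1)$ coefficient.

Since both signs of $Q$ occur, $\sum_\lambda O_\lambda=\kappa X$ for a constant $\kappa=\kappa(n_0)$. Also, $\sigma_i^\pm$ and $\delta\sigma_i^\pm Q$ are the half-sum and half-difference of two letters. Hence every matrix unit of charge $j\ne0$ on the arc is a combination of products of $|j|$ letters of that arc, with coefficients $O(1/\delta)$.

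Give each letter a variable $\xi_\lambda$, to be evaluated at $\xi$. Its support is the arc of $\lambda$, enlarged by $N+1$ sites on each side. By the hypothesis on $V$, the operator $e^{\tau H}$ is the value of the bounded family
$$W=\exp\Big(D+\frac1\kappa\sum_\lambda\xi_\lambda O_\lambda+\sum c_{\lambda_1\dots\lambda_j}\,\xi_{\lambda_1}O_{\lambda_1}\cdots\xi_{\lambda_j}O_{\lambda_j}\Big). \tag{8}$$
The last sum runs over words of $1\le j\le n_0$ letters with a common arc. Its coefficients are $O(\delta\tau^{1-j})=o(1)$.

### Step 2. The circuit

A *layer* is the set of translates of one letter by multiples of $n_0$. Suppose there are $k$ layers. For the $j$th layer put
$$\Lambda_j=\prod_\lambda\Big(1+\frac{\xi_\lambda O_\lambda}{2r\kappa}\Big),\qquad G_j=\prod_\lambda G_\lambda .$$
With $s=1/(r(2k+1))$, form the symmetric product
$$\big(e^{sD}\Lambda_1e^{sD}\cdots\Lambda_k\,e^{sD}\,\Lambda_k\cdots e^{sD}\Lambda_1e^{sD}\big)^r. \tag{9}$$
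In the second occurrence of each $\Lambda_j$, its factors are written in reverse order.

Each $\Lambda_j$ equals $G_j\,(\text{a product of slots})\,G_j^{-1}$. Between the layers of slots stand neutral nodes of the form $G_j^{-1}e^{sD}G_{j'}$, where $G=1$ at the ends of a period. Each slot has a *time* in $[0,1]$, namely $s$ times the number of factors $e^{sD}$ to its right.

Add a layer of identity nodes at both ends, and make all nodes leaky. Every leak factor $1+x\sigma_i^\pm$ stands between some $G_j$ and $G_j^{-1}$, possibly trivial ones. By Step 1 it is the value of
$$G_j^{-1}\Big(1+\sum_\lambda c_\lambda\xi_\lambda O_\lambda\Big)G_j,\qquad c_\lambda=O(\delta),$$
where the letters have a common arc. We take this expression as its power series. So the leaks insert into (9) boundedly many factors $1+o(1)\sum\xi_\lambda O_\lambda$ per site.

Call a set of slots a *cluster* if the product of its variables $\xi_\lambda$ is connected. Weight the set $\mathcal U$ of used slots by
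$$\Psi(\mathcal U)=\prod_{\text{maximal clusters }\mathcal C\subset\mathcal U}(1+\psi(\mathcal C)),$$
where $|\psi|\le\frac12$, and $\psi(\mathcal C)=0$ if $|\mathcal C|>N$. The result is a bounded family $W'$.

### Step 3. Choosing $\psi$

We show that $W'\equiv W$ for a suitable $\psi$ satisfying
$$|\psi|\le Cr^{-2}+o(1), \tag{10}$$
with $C$ independent of $r$.

For the moment, treat $D$ and the $O_\lambda$ as free noncommuting symbols. Fix a word $\lambda_1\dots\lambda_j$, with $1\le j\le N$, whose monomial is connected. In both $W$ and $W'$, the part containing exactly these letters in this order has the form
$$\int e^{(1-t_1)D}O_{\lambda_1}e^{(t_1-t_2)D}\cdots O_{\lambda_j}e^{t_jD}\,d\pi(t),$$
where $\pi$ is a signed measure on the simplex $1\ge t_1\ge\dots\ge t_j\ge0$. Since $D$ has no constant term, it suffices to match the moments of $\pi$ of degree at most $N$.

For $W$, Duhamel's expansion of (8) shows that $\pi$ is $\kappa^{-j}$ times Lebesgue measure, plus a measure of total variation $o(1)$.

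For $W'$, the measure is $(1+\psi)\pi_r$ plus terms in which some letter comes from a leak. Here $\pi_r$ is the discrete measure produced by (9). The leak terms are $o(1)$, and they involve $\psi$ only on clusters with fewer than $j$ slots.

One period of (9) is a palindrome. Its logarithm is therefore
$$r^{-1}\Big(D+\kappa^{-1}\sum\xi_\lambda O_\lambda\Big)+O(r^{-3}),$$
coefficient by coefficient in the free algebra. It follows that each fixed moment of $\pi_r$ is within $O(r^{-2})$ of the corresponding moment of $\kappa^{-j}$ times Lebesgue measure.

Proceed by induction on $j$. On the clusters that spell the given word, let $\psi$ be a polynomial of degree at most $N$ in their times. Matching the moments is a linear system for this polynomial, with right side $O(r^{-2})+o(1)$. Its matrix is the Gram matrix of the monomials under $\pi_r$. As $r\to\infty$, it converges to a multiple of the invertible Gram matrix of Lebesgue measure. For large $r$ the system thus has a solution satisfying (10).

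This matches all monomials of degree at most $N$ whose $\xi$-part is connected or empty. Now suppose the $\xi$-part has several components. The letter arcs of neighbouring components are separated by more than $N$ bonds, so one of these bonds is missing from the monomial. Setting the missing variables to zero cuts both series into tensor products over arcs, each containing one component. The coefficients agree by the connected case. Hence $W'\equiv W$.

### Step 4. Conclusion

Adding a slot changes boundedly many factors of $\Psi$. Since $\psi$ vanishes on clusters with more than $N$ slots, the change depends only on slots within a distance bounded in terms of $N$ and $n_0$. There are $O(r)$ such slots.

By (10), condition (5) holds with
$$\sum_{e'}d_{ee'}\le C/r+o(1).$$
Fix $r$ large. Then $\Psi$ is weak for small $\delta$.

Proposition 11 applies to each neutral node $G_j^{-1}e^{sD}G_{j'}$. Replacing these nodes gives a bounded family $\tilde W\equiv W$ whose value is a Lorentzian circuit with leak $x\ge\delta^{A+3}$.

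Let $m=\lfloor\delta^{-A-4}\rfloor$. Since $mx\ge\delta^{-1}/2$ and $L\le\delta^{-B}$, Proposition 8 gives
$$\operatorname{Tr}\tilde W^{2m}=(1+o(1))(\operatorname{Tr}\tilde W^m)^2 .$$

By Lemma 4, $\|\tilde W-W\|_j\le C\delta^{A+5}\|W\|_j$ for every $j\ge1$. The operator $W=e^{\tau H}$ is positive definite. For $j\in\{m,2m\}$, Hölder's inequality therefore gives
$$|\operatorname{Tr}\tilde W^j-\operatorname{Tr}W^j|\le\big((1+C\delta^{A+5})^j-1\big)\operatorname{Tr}W^j=o(1)\operatorname{Tr}W^j .$$
This proves Theorem 6 with $t=m\tau$. ∎

## 7. Proof of Theorem 1

We use two standard facts.

**Weak coupling** [4, 16]. There is an absolute $u_0\in(0,1)$ with the following property. Let $H=X+u\sum K_i+V$, where $0\le u\le u_0$ and $V$ is 2-periodic, symmetric, of fixed range, and has sufficiently small terms. Then for large $L$ and $t$,
$$\log\operatorname{Tr}e^{tH}=f_0Lt+O\big(Lt\,e^{-c\min(L,t)}\big), \tag{11}$$
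with $f_0$ independent of $L$ and $t$. Indeed, for a large fixed time step $t_0$, the matrix $e^{t_0(\sigma^++\sigma^--1)}$ is a rank-one projection up to $O(e^{-2t_0})$. Expanding around this projection gives a convergent polymer gas on the space-time torus.

**Lieb–Robinson bound** [17]. Consider a possibly time-dependent generator with one term of norm at most $J$ on each arc of length $\rho$. Evolve an observable of norm 1, supported on such an arc, for time $t$. If $d\ge C\rho(1+J\rho|t|)$, then deleting the terms at distance greater than $d$ changes the result by $O(e^{-d/\rho})$.

Put
$$A=\max(\alpha,1/u_0),\qquad \gamma=\delta^{A+4},\qquad B=50(A+4),$$
and choose a dyadic $\ell\in[\gamma^{-20},2\gamma^{-20}]$. Let $H$ be given by Proposition 5. It suffices to show that, for some $f$,
$$\log\operatorname{Tr}e^{M\delta^6H/2}=fLM+o(1)\qquad\text{for }L,M\in\{\ell,2\ell\}. \tag{12}$$
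Indeed, (1), (12) and Proposition 5 give $Z\le3e^{fLM}$, and then $\mathcal P(\ell,o(1))$. Proposition 3 finishes the proof.

If $\alpha<4$, then $\eta\to\infty$, and (12) is (11) applied to $H/\eta$.

Now let $\alpha\ge4$. By Theorem 6, the left side of (12) is $M\delta^6E_L/2+o(1)$. It remains to prove
$$E_{2\ell}=2E_\ell+o(1/\ell). \tag{13}$$

Join $AX$ to $H$ by a piecewise linear path $H(u)$, $0\le u\le1$. First switch on the hopping, then lower the field from $A$ to $\eta$, and finally switch on $V$. On both rings, the top eigenvalue stays simple with a gap of at least $\gamma$. This follows from (11) at $t=1/\delta$ and $t=2/\delta$ on the first piece, and from Theorem 6 on the other two.

We use quasi-adiabatic continuation [10]. Let $\Omega(u)$ be the real normalised top eigenvector, and put $R=\ell^{1/10}$. Define
$$\mathcal D(u)=\int w(t)\,e^{itH(u)}H'(u)e^{-itH(u)}\,dt,\qquad w(t)=\tfrac12\operatorname{sgn}(t)\operatorname{erfc}\frac{|t|}{2R}.$$
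We have $\int w(t)e^{i\omega t}dt=i(1-e^{-R^2\omega^2})/\omega$. First-order perturbation theory therefore gives
$$\|\Omega'-i\mathcal D\Omega\|\le C\ell\gamma^{-1}e^{-R^2\gamma^2},\qquad R^2\gamma^2\ge\ell^{1/10}.$$

Restrict the integral to $|t|\le R^2$. Evolve each local term of $H'(u)$ using only the terms of $H(u)$ within distance $R^3$. By the Gaussian tail of $w$ and the Lieb–Robinson bound, the error is smaller than every power of $1/\ell$.

The resulting generator has terms of range $O(R^3)$ and norm $O(R)$, and these terms are the same on both rings. The initial vector $\Omega(0)$ is the same product state on both rings. Since $R\cdot R^6=o(\ell)$, the Lieb–Robinson bound applies again, with $d=\ell/4$.

Hence the expectation of a local term of $H$ in $\Omega(1)$ is the same on both rings, up to an error smaller than every power of $1/\ell$. Summing the local terms gives (13), and Theorem 1 follows. ∎
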